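# Hitchin composition factors and proper affine actions of surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Danciger and Zhang proved that a closed surface group has no proper affine action with Hitchin linear part. We extend this to every linear part whose only faithful composition factor is Hitchin, and we show that no nontrivial normal subgroup acts properly. The theorem is sharp: two Hitchin factors, of dimensions 3 and 2, can support a proper action. We deduce that a closed surface group acts properly and affinely on $\mathbb R^d$ if and only if $d\ge5$. We also show that the adjoint of a Hitchin representation can be the linear part of a proper action, answering a question of Ghosh.

## 1. Introduction

Let $S$ be a closed oriented hyperbolic surface and let $\Gamma=\pi_1S$. "Proper" means properly discontinuous. A real representation of $\Gamma$ of dimension $d\ge2$ is *Hitchin* if its projectivization lies in a Hitchin component of $\mathrm{Hom}(\Gamma,\mathrm{PSL}_d(\mathbb R))$.

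### Previous results

Mess [Me], using Fried–Goldman [FG], showed that $\Gamma$ has no proper affine action on $\mathbb R^3$. Labourie [L1] excluded irreducible Fuchsian linear parts in all dimensions. Danciger–Zhang [DZ] excluded all Hitchin linear parts, and Labourie [L3] gave a second proof. Danciger and Zhang describe the other components of $\mathrm{Hom}(\Gamma,\mathrm{PSL}_d(\mathbb R))$ as intractable at the time.

In the other direction, Danciger–Guéritaud–Kassel [DGK] constructed proper actions on $\mathbb R^6$. Bridgeman–Canary–Sambarino [BCS] constructed such actions with linear part $\mathrm{Ad}\,\rho$, for every non-Fuchsian quasi-Fuchsian $\rho$ near the Fuchsian locus. To my knowledge, dimensions 4 and 5 were open.

For $\rho$ Hitchin, Ghosh [G1] and Sambarino [S2] proved that certain affine actions on $\mathfrak{sl}_d(\mathbb R)$ with linear part $\mathrm{Ad}\,\rho$ are not proper. Ghosh [G2] asked whether this holds for all of them.

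### New results

**Theorem A.** *Let $\Gamma$ act affinely on $\mathbb R^d$. Suppose that at most one composition factor of the linear part, counted with multiplicity, is a faithful representation of $\Gamma$. Suppose that this factor, if it exists, is Hitchin or has dimension at most 3. Then no nontrivial normal subgroup of $\Gamma$ acts properly.*

The main theorem of [DZ] is the case where the linear part is itself Hitchin and the subgroup is $\Gamma$. Theorem A allows arbitrary extensions, on both sides, of a Hitchin representation by representations that factor through proper quotients of $\Gamma$. This is not a formal consequence of [DZ]. A composition factor need not inherit an affine action, and an extension of a non-proper action can be proper.

The next theorem shows that "at most one" cannot be weakened. It also shows that "Hitchin" cannot be replaced by "Borel Anosov" in [DZ].

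**Theorem B.** *For every odd $d\ge5$, the group $\Gamma$ has a proper affine action on $\mathbb R^d$ whose linear part is Borel Anosov and has exactly two composition factors. These are Hitchin, of dimensions $3$ and $d-3$. For no other $d$ is there a proper action with Borel Anosov linear part.*

**Theorem C.** *The group $\Gamma$ has a proper affine action on $\mathbb R^d$ if and only if $d\ge5$.*

The answer to Ghosh's question is negative.

**Theorem D.** *For every $d\ge3$ there are Hitchin representations $\rho:\Gamma\to\mathrm{SL}_d(\mathbb R)$, arbitrarily close to any given Fuchsian one, such that $\mathrm{Ad}\,\rho$ is the linear part of a proper affine action on $\mathfrak{sl}_d(\mathbb R)$.*

Section 7 determines, for all $d\ne5,6$, which components of $\mathrm{Hom}(\Gamma,\mathrm{PSL}_d(\mathbb R))$ contain the linear part of a proper action.

The main tool for Theorem A is Proposition 3.3. It is a version of the opposite sign lemma of Margulis [Ma] and Abels–Margulis–Soifer [AMS] that survives extensions. We combine it with a theorem from [L3]. The constructions use holomorphic differentials, as in [L1], and a monotonicity criterion in the spirit of [DGK]. The positivity behind them is of the same kind as in Wolf's formula for the Hessian of length [W] and in Yao–Zhang's second variation formula near Barbot representations [YZ].

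## 2. Preliminaries

We use the same letter for an affine map and its linear part. We identify $\Gamma$ with a Fuchsian group, and write $\gamma^\pm\in\partial\mathbb H^2$ for the attracting and repelling fixed points of $\gamma\neq1$.

Two nontrivial elements share a fixed point if and only if they commute, and then they lie in a common cyclic subgroup. A nontrivial normal subgroup has full limit set. It therefore contains a nonabelian free group and has no finite orbit in $\partial\mathbb H^2$. Consequently derived subgroups and finite intersections of nontrivial normal subgroups are nontrivial. Since $\Gamma$ is torsion-free, proper actions of its subgroups are free.

We use two facts about a Hitchin representation $\rho_0:\Gamma\to\mathrm{SL}(H)$.

**(H1)** [L2] Each $\rho_0(\gamma)$ with $\gamma\ne1$ has real eigenvalues of distinct moduli. The ratios of consecutive moduli tend to infinity with the translation length of $\gamma$. The attracting flag of $\rho_0(\gamma)$ is $\xi(\gamma^+)$, where $\xi$ is an equivariant map sending distinct points to transverse flags.

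**(H2)** (Guichard; see Sambarino [S1].) The Lie algebra of the Zariski closure is simple and irreducible on $H$. It is $\mathfrak{sl}(H)$, $\mathfrak{sp}(H)$, $\mathfrak{so}(k+1,k)$, the principal $\mathfrak{sl}_2$, or $\mathfrak g_2\subset\mathfrak{so}(4,3)$. In particular, if every element of the identity component has eigenvalue 1, then $\dim H=2k+1$ and $\rho_0(\Gamma)$ lies in a conjugate of $\mathrm{SO}(k+1,k)$.

### Margulis invariants

Let $H$ be oriented, with a form of signature $(k+1,k)$, where $k\geq1$. Isotropic $k$-planes $E,F$ are *transverse* if $E\cap F^\perp=0$. In that case choose dual bases $(e_i)$ of $E$ and $(e'_i)$ of $F$. Let $\nu(E,F)$ be the unit vector in $E^\perp\cap F^\perp$ for which $(e_1,\dots,e_k,\nu,e_1',\dots,e_k')$ is positively oriented. The map $\nu$ is $\mathrm{SO}(H)$-equivariant, and

$$\nu(F,E)=(-1)^k\nu(E,F),\qquad \nu(E,F)\equiv\nu(E,F')\pmod E. \tag{1}$$

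The first identity comes from $k$ transpositions. The second holds because the unipotent radical of the stabilizer of $E$ is transitive on the planes transverse to $E$ and is trivial on $E^\perp/E$.

Let $g$ be an affine map whose linear part lies in $\mathrm{SO}(H)$ and has expanding and contracting subspaces $E_g^\pm$ of dimension $k$. Put $\nu_g=\nu(E_g^+,E_g^-)$. The *Margulis invariant*

$$\alpha(g)=\langle gp-p,\nu_g\rangle$$

does not depend on the point $p$. It satisfies $\alpha(g^{-1})=(-1)^{k+1}\alpha(g)$.

**(H3)** [L3] Let $\Gamma$ act affinely with Hitchin linear part in $\mathrm{SO}(k+1,k)$. There is a Hölder function $F$ on $T^1S$ whose integral over the closed geodesic of each $\gamma\neq1$ is $\alpha(\gamma)$. Its integral against a certain flow-invariant probability measure of full support is zero. This measure comes from the Bowen–Margulis measure of Labourie's last root flow.

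**Lemma 2.1.** *In the setting of (H3), let $k$ be odd and let $N$ be a nontrivial normal subgroup. Then $\alpha$ is neither everywhere positive nor everywhere negative on $N\setminus\{1\}$.*

*Proof.* Suppose it is positive; the other case is symmetric. Given $\gamma\neq1$ in $\Gamma$, choose $h\in N$ not commuting with $\gamma$, and put $c_j=\gamma^jh\gamma^{-j}h^{-1}\in N$. The length measure on the closed orbit of $c_j$, divided by $j$, converges to the sum of those of $\gamma$ and $\gamma^{-1}$. Hence $\alpha(c_j)/j\to2\alpha(\gamma)$, so all periods of $F$ are nonnegative.

By the positive Livšic theorem [LT], $F$ is the sum of a derivative along the flow and a continuous nonnegative function. By (H3), this nonnegative function vanishes. Thus $\alpha\equiv0$, a contradiction. ∎

## 3. Non-properness in the presence of fixed vectors

Throughout this section we assume the following.

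$(*)$ *A nontrivial normal subgroup $N$ of $\Gamma$ acts properly on an affine space $B$ with direction $W$, and fixes every vector of a subspace $U\subset W$.*

Put $H=W/U$ and $\bar B=B/U$. The action on $\bar B$ need not be proper.

**Lemma 3.1.** *There do not exist $h\in N$, a sequence $\gamma_j\in N$ converging to a point of $\partial\mathbb H^2$ not fixed by $h$, and points $z_j\in B$, such that*

1. *the points $\gamma_j^{-1}z_j$ are bounded modulo $U$, and*
2. *the vectors $\gamma_j^{-1}(hz_j-z_j)$ are bounded.*

*Proof.* Translating $z_j$ by a vector of $U$ does not change $hz_j-z_j$. So we may assume that $p_j=\gamma_j^{-1}z_j$ is bounded. By condition 2, the element $\gamma_j^{-1}h\gamma_j$ moves $p_j$ a bounded distance. By properness these elements form a finite set. Then $d(h\gamma_jo,\gamma_jo)$ is bounded for $o\in\mathbb H^2$, so $h$ fixes $\lim\gamma_j$. ∎

**Lemma 3.2.** *Let $g\in N$ fix a point $p\in\bar B$. Let $E'\subset E\subset H$ be $g$-invariant subspaces. Suppose that the maps $g^{-j}|_E$, $j\ge0$, are bounded, and that $1$ is not an eigenvalue of $g|_{E'}$. Then $(h-1)E+E'\ne H$ for every $h\in N$ not commuting with $g$.*

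*Proof.* Otherwise there is $z\in B$ whose image $\bar z$ lies in $p+E$ and satisfies $h\bar z-\bar z\in E'$. The preimage of $E'$ in $W$ is isomorphic to $U\oplus E'$ as a $g$-module, because the two parts have no common eigenvalue. So $\gamma_j=g^j$ and $z_j=z$ contradict Lemma 3.1. ∎

Now let $\Lambda$ be $N$ or $\Gamma$. In the second case, assume that the action on $B$ extends to $\Gamma$ and preserves $U$. Suppose that $\Lambda$ acts on $H$ by $\psi\rho_0$, where

$$\rho_0:\Lambda\to\mathrm{SO}(k+1,k),\qquad\psi:\Lambda\to\mathbb R_{>0},\qquad\psi|_N=1.$$

Call $g\in\Lambda$ *regular* if there is a $g$-invariant splitting $H=E_g^+\oplus E_g^0\oplus E_g^-$, of dimensions $k,1,k$, with these properties:

- The moduli of the eigenvalues on $E_g^+$ exceed $1$, $\psi(g)$, and the moduli of all eigenvalues of $g|_U$.
- The moduli of the eigenvalues on $E_g^-$ are less than $1$ and $\psi(g)$.

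Then $E_g^\pm$ are transverse isotropic planes, and $\nu_g=\nu(E_g^+,E_g^-)$ spans $E_g^0$, with eigenvalue $\psi(g)$. There is a unique $g$-invariant line $\ell_g\subset\bar B$ parallel to $\nu_g$.

Choose an affine function $t_g$ on $\bar B$ with linear part $\langle\cdot,\nu_g\rangle$. If $\psi(g)=1$, then $t_g\circ g=t_g+\alpha(g)$. Otherwise we normalize $t_g$ so that $t_g\circ g=\psi(g)t_g$.

We also assume:

**(T)** *For all regular $g,g'\in\Lambda$ there is $c\in N$ such that $cE_{g'}^+$ is transverse to both $E_g^+$ and $E_g^-$.*

**Proposition 3.3.** *Under these assumptions:*

- **(a)** *If $k$ is even, $N$ has no regular element.*
- **(b)** *If $k$ is odd, $\alpha(g)\alpha(g')>0$ for all regular $g,g'\in N$.*
- **(c)** *If $k$ is odd, there is no $s\in\Lambda$ such that $s$ and $s^{-1}$ are regular and $\psi(s)>1$.*

*Proof.* Suppose that one of the statements fails. We choose regular elements $g_1,g_2$ and integers $a_j,b_j\to+\infty$ as follows.

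- In case (a), let $g\in N$ be regular. Take $g_1=g^{-1}$, $g_2=cgc^{-1}$ and $a_j=b_j=j$. Then $\alpha(g_1)+\alpha(g_2)=0$.
- In case (b), we may assume that $\alpha(g)$ and $\alpha(g')$ have opposite signs, or that $g=g'$ and $\alpha(g)=0$. Take $g_1=g$ and $g_2=cg'c^{-1}$, with $a_j\alpha(g_1)+b_j\alpha(g_2)$ bounded.
- In case (c), take $g_1=s^{-1}$, $g_2=csc^{-1}$ and $a_j=b_j=j$.

Write $E_i^\pm,\nu_i,\ell_i,t_i$ for the data of $g_i$. By (T), choose $c\in N$ so that $E_2^+$ is transverse to $E_1^\pm$, and $h\in N$ so that $hE_1^+$ is transverse to $E_1^+$.

In every case $\gamma_j=g_1^{a_j}g_2^{b_j}$ belongs to $N$. Transversality implies that neither $g_2$ nor $h$ commutes with $g_1$. Hence $\gamma_j\to g_1^+$, and $h$ does not fix this point. We will find points $z_j$ contradicting Lemma 3.1.

*Step 1: subspaces on which $\gamma_j^{-1}$ is bounded.* Let $\tilde E_i\subset W$ be the sum of the generalized eigenspaces for the $k$ eigenvalues of $g_i$ of largest modulus. It projects isomorphically onto $E_i^+$. The $g_1$-invariant complement of $\tilde E_1$ is the preimage of $(E_1^-)^\perp$, which meets $\tilde E_2$ trivially. Therefore

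$$\tilde D_j:=g_1^{a_j}\tilde E_2\longrightarrow\tilde E_1,\qquad \big\|\gamma_j^{-1}|_{\tilde D_j}\big\|\longrightarrow0. \tag{2}$$

Since $\tilde E_1\cap U=0$ and $\gamma_j$ fixes $U$, the maps $\gamma_j^{-1}$ are uniformly bounded on $U\oplus\tilde D_j$. Let $D_j$ be the image of $\tilde D_j$ in $H$.

By transversality, $\ell=(\ell_2+E_2^+)\cap(\ell_1+E_1^-)$ is a line with direction $w=\nu(E_2^+,E_1^-)$. By (1),

$$w\equiv\nu_1\pmod{E_1^-},\qquad w\equiv\nu_2\pmod{E_2^+}. \tag{3}$$

So $t_2=t_1+C$ on $\ell$, for a constant $C$. The line $\ell$ is the graph of an affine map $\ell_1\to E_1^-$, and also of an affine map $\ell_2\to E_2^+$. The eigenvalue inequalities give $g_1^{a_j}\ell\to\ell_1$ and $g_2^{-b_j}\ell\to\ell_2$. In particular,

$$P_j:=g_1^{a_j}\ell+D_j\longrightarrow \ell_1+E_1^+.$$

We claim that $\gamma_j^{-1}\bar z_j$ is bounded for every bounded sequence $\bar z_j\in P_j$. Write $\bar z_j=x_j+v_j$, where $x_j\in g_1^{a_j}\ell$ and $v_j\in D_j$ are bounded. By (2), $\gamma_j^{-1}v_j\to0$. Also,

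$$t_2(\gamma_j^{-1}x_j)=\begin{cases}t_1(x_j)+C-a_j\alpha(g_1)-b_j\alpha(g_2)&\text{in cases (a), (b)},\\ t_1(x_j)+\psi(s)^{-j}C&\text{in case (c)}.\end{cases}$$

This is bounded. The point $\gamma_j^{-1}x_j$ lies on $g_2^{-b_j}\ell$, which converges to $\ell_2$, so the claim follows.

It remains to find bounded points $z_j$ above $P_j$ satisfying condition 2 of Lemma 3.1.

*Step 2: $k$ odd.* Put $E=E_1^+$. We show that the map $E^\perp\to H/E$, $v\mapsto hv-v$, is an isomorphism. If $v$ is in its kernel, then $v\in E^\perp\cap(h^{-1}E)^\perp$, so $v$ is a multiple of $\nu(E,h^{-1}E)$. By (1),

$$h\nu(E,h^{-1}E)=\nu(hE,E)=-\nu(E,hE)\equiv-\nu(E,h^{-1}E)\pmod E.$$

Thus $2v\in E$, which forces $v=0$. Both spaces have dimension $k+1$, so the map is an isomorphism.

The affine maps $P_j\to H/D_j$, $\bar z\mapsto h\bar z-\bar z$, therefore converge to an affine isomorphism. For large $j$ they have zeros $\bar z_j$, which form a bounded sequence. Choose bounded lifts $z_j\in B$. The vectors $hz_j-z_j$ are bounded and lie in $U\oplus\tilde D_j$, so condition 2 holds. This proves (b) and (c).

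*Step 3: $k$ even.* For regular $g\in N$, lift $\nu_g$ to a vector $\tilde\nu$ in the generalized $1$-eigenspace of $g$ on $W$. The vector $\beta(g)=g\tilde\nu-\tilde\nu\in U$ is independent of the lift and invariant under conjugation in $N$. Since $k$ is even, $\nu_{g^{-1}}=\nu_g$, so $\beta(g^{-1})=-\beta(g)$. Hence $\beta(g_1)+\beta(g_2)=0$.

Let $\tilde w\in W$ lift $w$. By (3), $\tilde w=\tilde\nu_1+e_1=\tilde\nu_2+e_2$, where the $\tilde\nu_i$ are lifts as above, $g_1^je_1\to0$ and $g_2^{-j}e_2\to0$. Put $w_j=g_1^j\tilde w-j\beta(g_1)$. Then

$$w_j\to\tilde\nu_1,\qquad\gamma_j^{-1}w_j=g_2^{-j}\tilde w-j\beta(g_1)\to\tilde\nu_2.$$

So $\gamma_j^{-1}$ is uniformly bounded on $U\oplus\mathbb Rw_j\oplus\tilde D_j$. This space is the preimage of the direction of $P_j$.

The directions of the limits of $P_j$ and $h^{-1}P_j$ span $H$. Hence, for large $j$, there are bounded points $z_j\in B$ above $P_j\cap h^{-1}P_j$. The vectors $hz_j-z_j$ are bounded and lie in the space just described, so condition 2 holds. This proves (a). ∎

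## 4. Non-existence

### Proof of Theorem A

Let $A$ be the affine space and $V$ its direction. Suppose that a nontrivial normal subgroup $N$ acts properly. Let $H=U'/U$ be the faithful factor, where $U\subset U'\subset V$ are terms of a composition series. If there is no faithful factor, put $U=U'=V$.

*Step 1: reduction to $(*)$.* Intersect $N$ with the kernels of all the non-faithful factors. It then acts unipotently on $U$ and on the affine space $A/U'$. Passing to a sufficiently deep derived subgroup, we may assume that it acts trivially on both and lies in $[\Gamma,\Gamma]$. It is still a nontrivial normal subgroup of $\Gamma$.

Now $(*)$ holds for every fibre $B$ of $A\to A/U'$. If $H=0$, then $N$ acts faithfully on $B$ by translations, which is impossible. So $H\neq0$. Let $L$ be the Zariski closure of the image of $N$ in $\mathrm{SL}(H)$.

*Step 2: the case where $\dim H\le3$ and $H$ is not Hitchin.* Since $H$ is irreducible and $N$ is normal, $L$ is reductive. Since $H$ is faithful, the derived group of the identity component of $L$ is nontrivial. Its fixed subspace is $\Gamma$-invariant, hence zero. It follows that $L$ is $\mathrm{SL}_2$, $\mathrm{SL}_3$, $\mathrm{SO}(3)$ or $\mathrm{SO}(2,1)$.

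If $L=\mathrm{SO}(3)$, then $N$ is a discrete subgroup of a compact extension of a nilpotent Lie group. It is then amenable, although it contains a nonabelian free group.

Suppose that $L=\mathrm{SL}(H)$. Choose $g\in N$ whose complex eigenvalues on $H$ are distinct and different from 1. It fixes a point of $\bar B$. Let $E\subset H$ correspond to the eigenvalues of modulus at least 1. Replacing $g$ by $g^{-1}$ if necessary, $E$ has codimension at most one. By Zariski density, some $h\in N$ not commuting with $g$ satisfies $hE+E=H$. This contradicts Lemma 3.2 with $E'=E$.

Suppose that $L=\mathrm{SO}(2,1)$. Since $\Gamma$ normalizes $L$, it acts on $H$ by a character times a representation $\rho_0$ into $\mathrm{SO}(2,1)$. The kernel of $\rho_0$ is abelian and normal, hence trivial. As $H$ is not Hitchin, $\rho_0$ is not discrete. By Zariski density and simplicity, the closure of $\rho_0(\Gamma)$ contains $\mathrm{SO}_0(2,1)$. So does the closure of its normal subgroup $\rho_0(N)$. In particular (T) holds with $\Lambda=N$, and some $e\in N$ acts on $H$ as a nontrivial rotation about a timelike vector $\tau$.

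If $e$ fixes a point of $\bar B$, we contradict Lemma 3.2 by taking $E=H$, $E'=\tau^\perp$, and any $h\in N$ with $h\tau\ne\pm\tau$.

Otherwise, after rescaling $\tau$, the map $e$ translates a line of $\bar B$ by $\tau$. Choose $m_j\to\infty$ such that the linear part of $e^{m_j}$ on $H$ tends to the identity. Choose a regular $g\in N$ with $\langle\tau,\nu_g\rangle\ne0$. For large $j$ the elements $e^{\pm m_j}g$ are regular, and

$$\alpha(e^{\pm m_j}g)/m_j\longrightarrow\pm\langle\tau,\nu_g\rangle.$$

This contradicts Proposition 3.3(b).

*Step 3: a Hitchin factor must be orthogonal.* From now on $H$ is Hitchin. Write the action on $H$ as $\psi\rho_0$, where $\psi$ is a real character and $\rho_0$ takes values in $\mathrm{SL}(H)$. By (H2), $L$ contains the identity component of the Zariski closure of $\rho_0(\Gamma)$. In particular, $N$ acts irreducibly on $H$.

Suppose that some $g\in N$ has no eigenvalue 1 on $H$. Then $g$ fixes a point of $\bar B$. Replacing $g$ by $g^{-1}$ if necessary, the sum $E$ of its eigenspaces of modulus at least 1 has dimension at least $\frac12\dim H$. By (H1), $hE+E=H$ for every $h$ not commuting with $g$. This contradicts Lemma 3.2.

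So every element of $L$ has eigenvalue 1. By (H2), $\rho_0$ takes values in $\mathrm{SO}(k+1,k)$. By (H1), every nontrivial element of $N$ is regular, and (T) holds because $N$ has no finite orbit in $\partial\mathbb H^2$. Proposition 3.3(a) shows that $k$ is odd.

*Step 4: the factor $H$ is a quotient of $V$.* Fix $g\in N\setminus\{1\}$. The function $p\mapsto\langle gp-p,\nu_g\rangle$ is affine on $A/U$. Its values are the Margulis invariants of $g$ on the fibres $\bar B$. By Proposition 3.3(b) it has no zero, so it is constant. Thus

$$\langle gv-v,\nu_g\rangle=0\qquad\text{for all }v\in V/U.$$

Fix $v\in V/U$. It follows that every element of $N$ fixes pointwise a line in the affine space $v+H$.

Let $L'$ be the Zariski closure of the image of $N$ in $\mathrm{Aff}(v+H)$. Write affine maps as matrices of size $2k+2$. The closed condition $\operatorname{rank}(g-1)\le2k$ then holds throughout $L'$.

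The translations in $L'$ form an $N$-invariant subspace of $H$. If this subspace were $H$, then $L'$ would contain an element with regular linear part and nonzero Margulis invariant, for which the rank is $2k+1$. So $L'$ embeds in $\mathrm{GL}(H)$ as an irreducible group. It is therefore reductive, and complete reducibility gives a fixed point in $v+H$.

Hence $V/U=H\oplus(V/U)^N$. The second summand is $\Gamma$-invariant because $N$ is normal. Let $U_1\subset V$ be its preimage, so that $V/U_1\cong H$. The group $N$ acts trivially on $U$ and on $U_1/U$, so $N_1=[N,N]$ acts trivially on $U_1$.

*Step 5: conclusion.* Pass to a subgroup of $\Gamma$ of index at most two, so that $\psi>0$. Section 3 now applies with $B=A$, the subspace $U_1$, the normal subgroup $N_1$, and $\Lambda=\Gamma$.

Suppose that $\psi(t)>1$ for some $t\in\Gamma$. Choose $g\in N_1\setminus\{1\}$ and put $s=tg^m$. No element of $\Gamma$ sends $g^+$ to $g^-$, so the translation length of $s$ tends to infinity with $m$. Both $\psi(s)$ and $s|_{U_1}$ are independent of $m$. By (H1), $s$ and $s^{-1}$ are regular for large $m$. This contradicts Proposition 3.3(c).

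Thus $\psi=1$, and $\Gamma$ acts on $A/U_1$ with Hitchin linear part in $\mathrm{SO}(k+1,k)$. By Proposition 3.3(b), $\alpha$ has constant nonzero sign on $N_1\setminus\{1\}$. This contradicts Lemma 2.1. ∎

### Two further obstructions

**Proposition 4.1.** *The group $\Gamma$ has no proper affine action on $\mathbb R^d$ for $d\le4$.*

*Proof.* Suppose that it has one. Pass to a finite-index subgroup, so that the Zariski closure $M$ of the linear part is connected. One-dimensional representations are never faithful. By Theorem A, either the linear part is irreducible of dimension 4, or it has two faithful factors of dimension 2.

A faithful irreducible real representation of $\Gamma$ of dimension 2 is absolutely irreducible. So in both cases every complex composition factor has dimension 2 or 4.

On such a factor, the derived group of the image of $M_{\mathbb C}$ is $\mathrm{SL}_2$, $\mathrm{SL}_4$, $\mathrm{Sp}_4$, $\mathrm{SO}_4$ or $\mathrm{Sym}^3\mathrm{SL}_2$. Each of these contains $-1$. Thus, on each factor, $\det(g-1)$ is a nonzero polynomial on the irreducible variety $M_{\mathbb C}$. The product of these polynomials is nonzero at some $\gamma\in\Gamma$. This nontrivial element has a fixed point, a contradiction. ∎

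**Proposition 4.2.** *If $\Gamma$ acts freely and affinely on $\mathbb R^d$ with Borel Anosov linear part, then $d$ is odd.*

*Proof.* Let $\lambda_1(\gamma)>\dots>\lambda_d(\gamma)$ be the logarithms of the moduli of the eigenvalues. The Anosov splitting gives continuous functions $F_i$ on $T^1S$ with periods $\lambda_i$, such that $\int F_i\,d\mu>\int F_{i+1}\,d\mu$ for every invariant probability measure $\mu$.

By freeness, each closed-orbit measure lies in one of the disjoint closed sets $\{\mu:\int F_i\,d\mu=0\}$. Closed-orbit measures are dense [Si] in the connected space of invariant probability measures. Hence $\lambda_i\equiv0$ for a single index $i$. Since $\lambda_i(\gamma^{-1})=-\lambda_{d+1-i}(\gamma)$, we get $d=2i-1$. ∎

## 5. Proper actions with two Hitchin factors

Lift $\Gamma$ to $G=\mathrm{SL}_2(\mathbb R)$. In its Lie algebra $\mathfrak g$ take

$$X=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Y=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad R=\tfrac12\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

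Then $[X,Y]=-R$, $[R,X]=Y$ and $[R,Y]=-X$. Let $\partial_Z$ be the left-invariant vector field of $Z\in\mathfrak g$. Functions on $S$ are the functions on $\Gamma\backslash G$ killed by $\partial_R$. On them the Laplacian is $\Delta=\partial_X^2+\partial_Y^2$.

For a $G$-module $E$ and a map $s:G\to E$, put $\nabla_Zs=\partial_Zs+Z\cdot s$. This connection is flat: it becomes the ordinary derivative when $s(g)$ is replaced by $g\,s(g)$. For an $E$-valued 1-form $\beta$, put

$$d\beta(Z,Z')=\nabla_Z\beta(Z')-\nabla_{Z'}\beta(Z)-\beta([Z,Z']).$$

A closed form with $\beta(R)=0$ has a primitive on $G$, since an orbit of $\partial_R$ generates $\pi_1G$.

Call $\beta$ *basic* if it is left $\Gamma$-invariant, $\beta(R)=0$ and $d\beta(R,\cdot)=0$. Basic forms are the pullbacks of 1-forms on $S$ with values in the flat bundle of $E$.

**Lemma 5.1.** *Let $\Gamma$ act on an affine space $A$. Suppose that $\mathcal L:A\times G\to\mathbb R$ is continuous, that $\mathcal L(\gamma p,\gamma g)=\mathcal L(p,g)$, and that $\partial_X\mathcal L\ge\varepsilon>0$. Then the action is proper.*

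*Proof.* Let $K\subset A$ be compact, and suppose that $p,\gamma^{-1}p\in K$. Write $\gamma=k_1e^{TX}k_2$ with $k_i\in\mathrm{SO}(2)$ and $T\ge0$. Then

$$\varepsilon T\le\mathcal L(p,k_1e^{TX})-\mathcal L(p,k_1)=\mathcal L(\gamma^{-1}p,k_2^{-1})-\mathcal L(p,k_1).$$

The right side is bounded in terms of $K$. As $\Gamma$ is discrete, only finitely many $\gamma$ occur. ∎

The next lemma writes the classical Eichler–Shimura forms in this frame.

**Lemma 5.2.** *Let $v\in E\otimes\mathbb C$ satisfy $R\cdot v=\frac{ir}2v$ and $Y\cdot v=-iX\cdot v$, where $r\ge1$ is an integer. There is a nonzero smooth function $q:\Gamma\backslash G\to\mathbb C$, with $\partial_Rq=-\frac{i(r+2)}2q$, such that the following form is closed:*

$$\beta(X)=qv,\qquad\beta(Y)=-iqv,\qquad\beta(R)=0.$$

*Proof.* By Riemann–Roch there is a nonzero holomorphic automorphic form $\phi$ of weight $r+2$ for $\Gamma$. Put $q(g)=\phi(g\cdot i)(g_{21}i+g_{22})^{-r-2}$. Differentiation gives the formula for $\partial_Rq$, and also $\partial_Yq=-i\partial_Xq$. Hence

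$$\nabla_R(qv)=-iqv,\qquad\nabla_Y(qv)=-i\nabla_X(qv).$$

The first identity gives $d\beta(R,\cdot)=0$, and the second gives $d\beta(X,Y)=0$. ∎

Let $X^*,Y^*,R^*$ be the dual basis of the coadjoint module $\mathfrak g^*$.

**Lemma 5.3.** *Let $\varphi\ge0$ be a nonzero smooth function on $S$. There is a basic $\mathfrak g^*$-valued form $c$ with $dc(X,Y)=\varphi R^*$, such that the $X^*$-coefficient of $c(X)$ is a strictly positive function $f$ on $S$.*

*Proof.* Solve $(2-\Delta)f=\varphi$. The strong maximum principle gives $f>0$. Put

$$c(X)=fX^*+(\partial_Yf)R^*,\qquad c(Y)=fY^*-(\partial_Xf)R^*,\qquad c(R)=0.$$

The nonzero entries of the coadjoint action are

$$\begin{aligned}X\cdot Y^*&=R^*,& Y\cdot X^*&=-R^*,& R\cdot X^*&=Y^*,\\ X\cdot R^*&=Y^*,& Y\cdot R^*&=-X^*,& R\cdot Y^*&=-X^*.\end{aligned}$$

Since $\partial_R\partial_Xf=\partial_Yf$ and $\partial_R\partial_Yf=-\partial_Xf$, we get $\nabla_Rc(X)=c(Y)$ and $\nabla_Rc(Y)=-c(X)$. So $c$ is basic. Finally,

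$$\nabla_Xc(Y)=(f-\partial_X^2f)R^*,\qquad\nabla_Yc(X)=(\partial_Y^2f-f)R^*,$$

and their difference is $\varphi R^*$. ∎

### Proof of Theorems B and C

Let $d\geq5$ be odd, let $r=d-4$, and let $E=\mathrm{Sym}^r\mathbb R^2$. Give $E$ an inner product for which $X,Y$ are symmetric and $R$ is skew.

Let $v\in E\otimes\mathbb C$ be an eigenvector of $R$ with the extreme eigenvalue $ir/2$. Since $[R,X-iY]=i(X-iY)$, we have $(X-iY)v=0$. So Lemma 5.2 gives a closed form $\beta$.

Let $J=\pm e^{\pi R}$ on $E$, with the sign chosen so that $Jv=iv$. This is possible because $r$ is odd. The map $J$ is orthogonal, satisfies $J^2=-1$, commutes with $R$, and anticommutes with $X$ and $Y$. Thus the bilinear form $\langle Jx,y\rangle$ is $G$-invariant, and

$$m:E\times E\to\mathfrak g^*,\qquad m(x,y)(Z)=\langle JZx,y\rangle,$$

is $G$-equivariant.

Put $b=\operatorname{Re}\beta$, $a=\operatorname{Re}(i\beta)$ and $u=\operatorname{Re}(qv)$. The forms $a$ and $b$ are closed and basic, and

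$$b(X)=u,\quad b(Y)=-Ju,\quad a(X)=Ju,\quad a(Y)=u,\quad R\cdot u=\tfrac r2Ju.$$

Since $\partial_Ru$ is a multiple of $Ju$, the nonzero function $|u|^2$ descends to $S$. Let $c$ and $f$ be given by Lemma 5.3 with $\varphi=r|u|^2$.

Define $A$ to be the set of pairs $(\sigma,s):G\to\mathfrak g^*\times E$ solving

$$\nabla s=b,\qquad\nabla\sigma=m(a,s)+c. \tag{4}$$

We check that this system is integrable. The first equation is solvable because $b$ is closed. For a solution $s$, the form $\eta=m(a,s)$ satisfies $\eta(R)=0$ and

$$d\eta(Z,Z')=m(a(Z'),b(Z))-m(a(Z),b(Z')).$$

So $d\eta(R,\cdot)=0$ and $d\eta(X,Y)=m(u,u)+m(Ju,Ju)$. The value of this covector on $Z$ is $\langle(JZ+ZJ)u,u\rangle$. It is zero for $Z=X,Y$, and it is $-r|u|^2$ for $Z=R$. Hence $\eta+c$ is closed, and the second equation is solvable.

Thus $A$ is an affine space of dimension $3+(r+1)=d$. The group $\Gamma$ acts affinely on it by $(\gamma p)(g)=p(\gamma^{-1}g)$. The linear part has the submodule $\{s=0\}\cong\mathfrak g^*$, with quotient $E$. Both factors are Hitchin.

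For an element of translation length $\ell$, the moduli of the eigenvalues are $e^{j\ell}$, with

$$j\in\{-1,0,1\}\cup\{-\tfrac r2,-\tfrac r2+1,\dots,\tfrac r2\}.$$

These exponents are distinct, so $\mathfrak g^*\oplus E$ is Borel Anosov. The linear part has conjugates arbitrarily close to this direct sum. It is therefore Borel Anosov, by openness of that condition [L2].

For $p=(\sigma,s)\in A$, define

$$\mathcal L(p,g)=\sigma(g)(X)-\tfrac12\langle X\cdot s(g),s(g)\rangle.$$

This function is $\Gamma$-invariant. Since $(X\cdot\sigma)(X)=0$ and $JXJ=X$, the equations (4) give

$$\partial_X\big(\sigma(X)\big)=\langle X\cdot u,s\rangle+f,\qquad\partial_Xs=u-X\cdot s.$$

As $X$ is symmetric, we obtain

$$\partial_X\mathcal L=f+|X\cdot s|^2\ \ge\ \min_S f>0.$$

By Lemma 5.1 the action is proper.

Together with Propositions 4.1 and 4.2, this proves Theorem B. The product of the five-dimensional action with a trivial action is proper, so proper actions exist in every dimension $d\geq5$. With Proposition 4.1, this proves Theorem C. ∎

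## 6. Proof of Theorem D

Give $S$ the hyperbolic structure of the given Fuchsian representation. Embed $\mathfrak g$ in $E=\mathfrak{sl}_d(\mathbb R)$ by the irreducible representation, so that $X$ is diagonal with distinct entries, $Y$ is symmetric and $R$ is skew. Let $G$ act on $E$ by conjugation. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Frobenius inner product and norm.

*Step 1: a path of Hitchin representations.* The matrix $v=(X-iY)^2$ is symmetric and nilpotent. It is nonzero because $d\ge3$. It satisfies the hypotheses of Lemma 5.2 with $r=4$. It is trace-orthogonal to $\mathfrak g$, since the eigenvalues of $\mathrm{ad}\,R$ on $\mathfrak g$ are $0,\pm i$.

Let $b=\operatorname{Re}\beta$. Then $b(X)$ and $b(Y)$ are symmetric, and $[R,b(X)]=-2b(Y)$. The skew matrix $[b(X),b(Y)]$ is trace-orthogonal to $X$ and $Y$, and

$$\operatorname{tr}\big(R\,[b(X),b(Y)]\big)=-2|b(Y)|^2.$$

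We solve $dc+b\wedge b=0$ with $c$ basic, using the splitting $E=\mathfrak g\oplus\mathfrak g^\perp$. Identify $\mathfrak g$ with $\mathfrak g^*$ by the trace form. For the $\mathfrak g$-component, use Lemma 5.3 with $\varphi=2|b(Y)|^2$, which is a constant multiple of $|q|^2$. The other component exists because $E$ has no invariant vectors, so $H^2(S;E)=0$ by Poincaré duality. We obtain

$$\operatorname{tr}(X\,c(X))=f>0.$$

Consider the curvature map $\omega\mapsto d\omega+\omega\wedge\omega$, from $C^{2,1/2}$ one-forms to $C^{1,1/2}$ two-forms on $S$. By Hodge theory and $H^2(S;E)=0$, its derivative at zero has a bounded right inverse. Its value at $tb+t^2c$ is $O(t^3)$. The implicit function theorem gives a smooth path of basic forms

$$\omega_t=tb+t^2c+O(t^3)$$

with zero curvature. The holonomies $\rho_t$ of the connections $\nabla+\omega_t$ on the $\mathbb R^d$-bundle deform the Fuchsian representation, so they are Hitchin.

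Put $\nabla^t=\nabla+\mathrm{ad}\,\omega_t$. Differentiating the flatness equation shows that $\dot\omega_t=\frac{d}{dt}\omega_t$ is $\nabla^t$-closed. The solutions $s:G\to E$ of $\nabla^ts=\dot\omega_t$ form an affine space $A_t$. The group $\Gamma$ acts on it with linear part $\mathrm{Ad}\,\rho_t$.

*Step 2: a section parallel along geodesics.* Let $\mathcal B_0$ be the Banach space of continuous maps from $\Gamma\backslash G$ to matrices with zero diagonal. Let $\mathcal B_1$ consist of those with continuous $\partial_X$-derivative, with the graph norm. For $\eta\in\mathcal B_1$, consider the off-diagonal part of

$$e^{-\eta}\partial_Xe^{\eta}+e^{-\eta}\big(X+\omega_t(X)\big)e^{\eta}. \tag{5}$$

It vanishes at $(t,\eta)=(0,0)$, where its derivative in $\eta$ is $\partial_X+\mathrm{ad}\,X:\mathcal B_1\to\mathcal B_0$. On the $j$-eigenspace of $\mathrm{ad}\,X$ this operator is $\partial_X+j$, with $j\ne0$ real. It is inverted by convolution along the flow with a one-sided decaying exponential.

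So there is a smooth path $\eta_t\in\mathcal B_1$, with $\eta_0=0$, for which (5) is diagonal. Then $F_t=e^{\eta_t}Xe^{-\eta_t}$ satisfies $\nabla^t_XF_t=0$.

Write $F_t=X+tQ+O(t^2)$, where $Q$ has zero diagonal. Differentiating at $t=0$ gives

$$\partial_XQ+[X,Q]=[X,b(X)].$$

Let $Q_j$ be the components of $Q$ in the eigenspaces of $\mathrm{ad}\,X$, and put $P=\sum_{j\ne0}|Q_j|^2/(2j)$. Since $b(X)$ is symmetric,

$$\partial_XP=\langle Q,b(X)\rangle-|Q|^2=\operatorname{tr}(Q\,b(X))-|Q|^2.$$

*Step 3: properness.* For $s\in A_t$, put $\mathcal L(s,\cdot)=\operatorname{tr}(F_ts)-tP$. This function is $\Gamma$-invariant. Using $\operatorname{tr}(X\,b(X))=0$, we get

$$\partial_X\mathcal L=\operatorname{tr}\big(F_t\,\dot\omega_t(X)\big)-t\,\partial_XP=t\big(2f+|Q|^2\big)+O(t^2).$$

The error is uniform on $\Gamma\backslash G$ and does not depend on $s$. For small $t>0$, Lemma 5.1 shows that the action on $A_t$ is proper. ∎

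## 7. The other components

Let $d\ge3$. By Hitchin's classification [H], exactly two non-Hitchin components of $\mathrm{Hom}(\Gamma,\mathrm{PSL}_d(\mathbb R))$ consist of projectivizations of linear representations. Call them $\mathcal C_0$ and $\mathcal C_1$, according to the second Stiefel–Whitney class $w_2$ of a lift. Let $\kappa$ be the genus of $S$, and read indices modulo 2. Say that a component is *realized* if it contains the projectivized linear part of a proper affine action on $\mathbb R^d$.

**Corollary 7.1.** *For $d\le4$, no component is realized. For $d\ge7$, the realized components are exactly $\mathcal C_0$ and $\mathcal C_1$. For $d=5,6$, the component $\mathcal C_{\kappa-1}$ is realized.*

*Proof.* Theorem C handles $d\le4$, and Theorem A excludes the Hitchin components.

The five-dimensional example is reducible, hence not Hitchin. Its flat bundle is topologically the sum of $\mathbb R\oplus TS$ and a plane bundle of Euler number $\pm(\kappa-1)$. So it has $w_2=\kappa-1$.

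Taking the product with any linear action preserves properness. Adding trivial summands realizes $\mathcal C_{\kappa-1}$ for all $d\ge5$. For $d\ge7$ we may also add a representation into $\mathrm{SL}_2(\mathbb R)$ of Euler number 1, which exists by [Mi]. This changes $w_2$. ∎

For $d=6$, the examples of [BCS] realize $\mathcal C_0$. Two cases are not decided here: the component $\mathcal C_\kappa$ for $d=5$, and the component $\mathcal C_1$ for $d=6$ when the genus is odd.
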